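\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcv}{\mathcal V}
\newcommand{\mcj}{\mathcal J}
\newcommand{\mcg}{\mathcal G}
\newcommand{\Real}{\mathbb R}
\newcommand{\Integers}{\mathbb Z}

\title[Asymptotics of resonance counting functions]
{Asymptotics of resonance counting functions for analytic convex obstacles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl law for the Dirichlet resonances of every planar obstacle whose boundary is a small analytic perturbation of a circle: on each nonphysical sheet, the number of resonances of modulus at most $r$ is asymptotic to $Cr^2$. For every strictly convex analytic planar obstacle we prove a Weyl law in a sector below the positive real axis. In both cases the resonances in closed subsectors obey a Bohr--Sommerfeld rule. The rule and the constants come from invariant curves of the billiard map with complex rotation numbers.
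\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the distribution of resonances for convex obstacles in the plane. We find the asymptotics of the counting function on every nonphysical sheet for all obstacles in a neighborhood of the disc, in a space of analytic curves. No symmetry, integrability or genericity is assumed.

Let $\mco\subset\Real^2$ be a bounded convex open set whose boundary is real analytic and has positive curvature $\kappa$. We dilate so that the perimeter is $2\pi$, and denote the area by $|\mco|$. The cut-off resolvent $\chi(-\Delta-\lambda^2)^{-1}\chi$ of the exterior Dirichlet problem continues meromorphically from $0<\arg\lambda<\pi$ to the logarithmic cover $\Lambda$ of $\mathbb C\setminus\{0\}$. Its poles are the \emph{resonances}, and we always count them with multiplicity. Let $n_m(r)$ be the number of modulus at most $r$ on the sheet
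$$\Lambda_m=\{\lambda\in\Lambda:\ m\pi<\arg\lambda<(m+1)\pi\}.$$

Our results are stated in terms of the billiard inside $\mco$. Let $z(s)$ be the counterclockwise parametrization of $\partial\mco$ by arclength. Let $D(s,s')$ be the holomorphic extension of the chord length $|z(s')-z(s)|$ from $s<s'<s+2\pi$, and let $D_1,D_2$ be its partial derivatives. An invariant curve on which the billiard map is conjugate to rotation by $2\alpha$ is described by a function $Z$, with $Z(y)-y$ periodic, such that
\begin{equation}\label{eq:EL}
D_2(Z(y-2\alpha),Z(y))+D_1(Z(y),Z(y+2\alpha))=0.
\end{equation}
Set
$$B(\alpha)=\frac1{2\pi}\int_0^{2\pi}D(Z(y),Z(y+2\alpha))\,dy,\qquad L(\alpha)=\tfrac12B'(\alpha).$$
Up to sign and scale, $B$ is Mather's $\beta$-function. For the disc, $B=2\sin\alpha$. In Section \ref{s:kam} we solve \eqref{eq:EL} for \emph{nonreal} $\alpha$. We also show that, for $\tau$ in an interval $(0,\tau_0)$, the equation
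\begin{equation}\label{eq:curve}
\alpha-B(\alpha)/B'(\alpha)=\tau
\end{equation}
has an analytic solution $\alpha(\tau)$ leaving the origin in the direction $e^{i\pi/3}$. The angle $\theta=-\arg L(\alpha(\tau))$ increases with $\tau$, so we may define
$$\varrho(\theta)=\frac{|B(\alpha(\tau))|^2}{4\pi\Im\alpha(\tau)}.$$

Call $\mco$ \emph{$(a_0,\epsilon)$-circular} if $\partial\mco$ has a $2\pi$-periodic parametrization which is holomorphic in $|\Im s|<a_0$ and differs there from $(\cos s,\sin s)$ by less than $\epsilon$. For the obstacles in our first theorem, $\tau$ and $\theta$ both range over $(0,\pi)$.

\begin{thm}\label{thm:main}
There are $a_0,\epsilon>0$ such that, for every $(a_0,\epsilon)$-circular obstacle $\mco$ and every $m\in\Integers\setminus\{0\}$,
$$n_m(r)=\left(\frac{|\mco|}{4\pi}+\int_0^\pi\varrho(\theta)\,d\theta\right)r^2+o(r^2),\qquad r\to\infty.$$
If $0<\theta_1<\theta_2<\pi$, the number of these resonances with $\theta_1\le\arg\lambda-m\pi\le\theta_2$ is $r^2\int_{\theta_1}^{\theta_2}\varrho+O(r)$.
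\end{thm}

Near the physical real axis no closeness to the disc is needed. Put $K=\frac1{2\pi}\int_0^{2\pi}\kappa^{2/3}ds$.

\begin{thm}\label{thm:convex}
For every strictly convex analytic obstacle $\mco\subset\Real^2$ there is a $\theta_0>0$ such that, for $0<\theta\le\theta_0$, the number of resonances with $|\lambda|\le r$ and $-\theta\le\arg\lambda<0$ is
$$r^2\int_0^\theta\varrho+o(r^2),\qquad r\to\infty.$$
Moreover, $\int_0^\theta\varrho=8\cdot3^{-7/4}\pi^{-1}K^{-3/2}\theta^{3/2}+O(\theta^2)$.
\end{thm}

By H\"older's inequality $K\le1$, with equality only for the disc. Thus in thin sectors any other such obstacle has asymptotically more resonances than the disc of the same perimeter.

Both theorems rest on a description of the individual resonances. For fixed $m\ne0$, large $N\in\mathbb N$, and $j\in\Integers$ with $\pi j/N$ in a compact subset of $(0,\tau_0)$, set
$$\tau_{N,j}=\frac{\pi j+\frac i2\log(im)}{N},\qquad\lambda_{N,j}=\frac{N}{L(\alpha(\tau_{N,j}))}.$$

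\begin{thm}\label{thm:bs}
Either let $\mco$ and $m$ be as in Theorem \ref{thm:main} and $J\subset(0,\pi)$ be compact, or let $\mco$ be as in Theorem \ref{thm:convex}, $m=1$, and $J\subset(0,\theta_0]$ be compact. Then there is a $C$ such that the following hold in the region $|\lambda|\ge C$, $\arg\lambda\in J$.
\begin{enumerate}
\item If $e^{im\pi}\lambda$ is a resonance, then $|\lambda-\lambda_{N,j}|\le C/N$ for some $N,j$.
\item Each $\lambda_{N,j}$ in the region has exactly two points $\lambda$, counted with multiplicity, within distance $C/N$ for which $e^{im\pi}\lambda$ is a resonance.
\end{enumerate}
\end{thm}

The resonances are symmetric under $\arg\lambda\mapsto\pi-\arg\lambda$. So when $m=1$ the theorem places the resonances below the positive real axis near the points $\overline{\lambda_{N,j}}$.

Vodev \cite{V} proved that $n_m(r)=O(r^2)$ for all smooth planar obstacles. Christiansen showed that in even dimensions $n_m$ has maximal order of growth for each $m\ne0$ \cite{C1}, and later obtained a lower bound of the sharp size for $m=\pm1$ \cite{C2}. As far as we know, the only obstacles for which a full counting function has been shown to have asymptotics are balls \cite{St,Z}. For potentials in dimension at least two, results of this kind concern radial, generic or random potentials \cite{Cu,DV,Sj2,Z}.

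For strictly convex obstacles much is known in the cubic regions $|\Im\lambda|\le C|\lambda|^{1/3}$ \cite{BG,BLR,HL,Sj1,SZ2}, which in the plane hold $O(r)$ resonances. In a sector of opening $\theta$, Sj\"ostrand and Zworski \cite{SZ1} proved the upper bound $O(\theta^{3/2})r^2$. Theorem \ref{thm:convex} replaces it by an asymptotic formula for analytic curves.

Theorem \ref{thm:bs} is a complex version of the rule of Keller and Rubinow \cite{KR} and Lazutkin \cite{La} for interior eigenvalues. Melin and Sj\"ostrand \cite{MS} discovered that complex invariant tori, which are free of small divisors, can describe all the eigenvalues of a non-selfadjoint operator with two degrees of freedom. Hitrik and Sj\"ostrand \cite{HS} name analytic convex obstacles as a long-term goal of that theory. We take this idea from them, though not their methods. Invariant curves and $\beta$-functions at complex rotation numbers are studied in \cite{CMSS} and, for billiards, in \cite{FKT}. We include a construction with the uniformity we need.

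We treat only the plane and the Dirichlet condition, and our proof of Theorem \ref{thm:main} requires $a_0$ to be large. We do not know whether its conclusion holds for all analytic convex obstacles.

As in \cite{C1}, we work on $\Lambda_0$, identified with the upper half plane, with
$$f_m(\lambda)=\det\big(I+m(S(\lambda)-I)\big),$$
where $S$ is the scattering matrix.

\begin{prop}\label{p:ch}\cite[Corollary 4.9]{CH}
For $m\ne0$ and $\lambda\in\Lambda_0$, the multiplicity of $e^{im\pi}\lambda$ as a resonance is the order of vanishing of $f_m$ at $\lambda$.
\end{prop}

The cited result is for $m>0$. The case $m<0$ follows from the symmetry of the resonances and \eqref{eq:sym} below.

A zero of $f_m$ gives a solution $\psi$ of a homogeneous integral equation on $\partial\mco$. Section \ref{s:kam} constructs the invariant curves. Each determines a complex deformation $\gamma$ of the boundary, on which Section \ref{s:phases} estimates some phase functions. In Section \ref{s:zeros} we show that the Fourier coefficients of $\psi$ on $\gamma$ concentrate near two frequencies, and deduce part (1) of Theorem \ref{thm:bs}. Section \ref{s:ca} contains a result which counts the zeros near the edges of a sheet. Section \ref{s:proofs} completes the proofs by deforming $\mco$ to the disc.

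\section{Invariant curves with complex rotation number}\label{s:kam}

We treat two cases together.

\emph{Case I:} $\mco$ is $(a_0,\epsilon)$-circular, with $a_0$ large and then $\epsilon$ small, and $m\neq0$. We join $\mco$ to the unit disc by interpolating the parametrizations linearly and rescaling.

\emph{Case II:} $\mco$ is any strictly convex analytic obstacle, $m=1$, and $\alpha$ is small. We join $\mco$ to the unit disc by interpolating the support functions linearly.

All estimates are uniform along these paths of obstacles. Functions are holomorphic in horizontal strips, which we shrink finitely many times without comment. In Case I each step costs a bounded width, so the strips contain all the contours we use if $a_0$ is large. In Case II the strips are thin but fixed, and the contours lie close to $\Real$. A holomorphic function is called \emph{real} if it is real for real arguments. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

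We have $D=2\sin\frac{s'-s}2\,Q^{1/2}$, where $Q$ is real, symmetric, periodic in each variable, positive for real arguments, and equal to $1$ on the diagonal. In Case I, $Q=1+O(\epsilon)\sin^2\frac{s'-s}2$. Also
$$D(s',s)=D(s,s'+2\pi)=-D(s,s'),$$
and $D=(s'-s)-\frac{1}{24}\kappa(s)^2(s'-s)^3+O((s'-s)^4)$.

Introduce Lazutkin's coordinate \cite{La} by $s=\ell(x)$, where $\ell(0)=0$ and $\ell'=K\kappa^{-2/3}$. Put $\delta=(x'-x)/2$. Since $D(\ell(x),\ell(x'))$ is odd in $\delta$ for fixed $x+x'$,
$$D(\ell(x),\ell(x'))=\ell(x')-\ell(x)+H(x,x'),\qquad H=2K^3(\sin\delta-\delta)+\delta^5E,$$
with $E$ holomorphic. For bounded $\delta$ the function $E$ is bounded, and in Case I it is $O(\epsilon)$.

Fix a small $c_0>0$ and let $\Theta=\{\alpha:|\alpha|<R,\ \Im\alpha>c_0|\alpha|\}$. In Case I take $R=3$ and $\mu=\epsilon|\alpha|$. In Case II take $R$ small and $\mu=|\alpha|$.

\begin{lemma}\label{l:kam}
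For $\alpha\in\Theta$, \eqref{eq:EL} has a solution $Z(y)=\ell(y+u(y))$, with $u=O(\mu)$ periodic and of mean zero. It is holomorphic in $(y,\alpha)$ and continuous in $\mco$. Define $T$, $p$ and $A$ by
$$T(Z(y))=Z(y+2\alpha),\quad p(s)=-D_1(s,Ts)=D_2(T^{-1}s,s),\quad A=B-2\alpha L,$$
and let $P$ be a primitive of $p$. Then
\begin{gather}
L=\frac1{2\pi}\int_0^{2\pi}p\,ds,\qquad D(s,Ts)=P(Ts)-P(s)+A,\label{eq:ident}\\
\begin{aligned}
p&=1+K^2\kappa^{2/3}(\cos\alpha-1)+O(|\alpha|^2\mu),\\
B&=2\alpha+2K^3(\sin\alpha-\alpha)+O(|\alpha|^3\mu).
\end{aligned}\label{eq:pB}
\end{gather}
\end{lemma}

\begin{proof}
We use the Banach algebra norm $\|w\|=\sum|\hat w_j|e^{a|j|}$, with $a>2R$ fixed (and large in Case I). As the unknown we take
$$w=\frac{u(y+2\alpha)-2u(y)+u(y-2\alpha)}{2\alpha^2},\qquad\hat w_j=-\frac{2\sin^2j\alpha}{\alpha^2}\,\hat u_j.$$
For $j\ne0$ we have $|\sin j\alpha|\ge c|\alpha|e^{|j|\Im\alpha}$ on $\Theta$. Hence $u(y)$, $u(y\pm2\alpha)$ and $v_\pm=\pm(u(y\pm2\alpha)-u(y))/(2\alpha)$ have norm at most $C\|w\|$, uniformly in $\alpha$.

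The term $\ell(x')-\ell(x)$ drops out of \eqref{eq:EL}. With $X=y+u$ and $\delta_\pm=\alpha(1+v_\pm)$ the equation becomes $G(w)=0$, where
\begin{align*}
G(w)&=(K\alpha)^{-3}\big[H_2(X(y-2\alpha),X(y))+H_1(X(y),X(y+2\alpha))\big]\\
&=\frac2{\alpha^{3}}\sin\frac{\delta_++\delta_-}2\,\sin\frac{\alpha^2w}2+O(\mu)=\frac{\sin\alpha}\alpha\,w+O(\|w\|^2+\mu).
\end{align*}
The map $G$ is holomorphic on a fixed ball about $0$. By Cauchy's estimates and the contraction principle, there is a unique small $w$ of mean zero for which $G(w)$ is a constant. It satisfies $\|w\|=O(\mu)$ and has the stated dependence on parameters. As in \cite{LM}, the constant vanishes, because shifting the contour in the first term gives
$$(K\alpha)^3\int_0^{2\pi}G(w)X'\,dy=\int_0^{2\pi}\frac d{dy}H(X(y),X(y+2\alpha))\,dy=0.$$

Differentiate the definition of $B$ in $\alpha$. The terms containing $\partial_\alpha Z$ cancel by \eqref{eq:EL}, leaving the formula for $L$. The function $D(s,Ts)-P(Ts)+P(s)$ has derivative zero, and its mean in $y$ is $B-2\alpha L$. Finally, \eqref{eq:pB} follows from $p=1+H_2/\ell'$, the formula for $H$, and $v_\pm=O(\mu)$.
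\end{proof}

Uniqueness gives two symmetries. First, reflecting $\mco$ and replacing $s$ by $-s$ turns $Z(y)$ into $-Z(-y)$ and $p(s)$ into $p(-s)$, and leaves $B$ unchanged. Second, if $Z$ solves \eqref{eq:EL} for $\alpha$, then $\overline{Z(\bar y)}$ solves it for $\pi-\bar\alpha$. In Case I we use this to extend $Z$ and $B$, so that $B(\pi-\bar\alpha)=\overline{B(\alpha)}$.

\begin{lemma}\label{l:curve}
Equation \eqref{eq:curve} has a solution $\alpha(\tau)$, holomorphic near an interval $(0,\tau_0)$, with $\Im\alpha>0$. Along it $A=-2\tau L$, and
\begin{equation}\label{eq:dtheta}
L^2\,d\tau=\tfrac12B\,dL,\qquad\frac{d\theta}{d\tau}>0,\qquad\varrho\,d\theta=\frac1\pi|L|^2\,d\tau.
\end{equation}
In Case II, $\alpha=e^{i\pi/3}K^{-1}(3\tau)^{1/3}(1+O(\tau^{1/3}))$. In Case I, $\tau_0=\pi$, $\alpha(\pi-\tau)=\pi-\overline{\alpha(\tau)}$ and $\theta(\pi-\tau)=\pi-\theta(\tau)$.
\end{lemma}

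\begin{proof}
In Case II the left side of \eqref{eq:curve} is $-\frac13K^3\alpha^3(1+O(\alpha))$, and Rouch\'e's theorem applies.

For the disc the left side is $\alpha-\tan\alpha$. If $\alpha=\alpha_1+i\alpha_2$ with $\alpha_2>0$, this is real exactly when
$$\cos2\alpha_1=\alpha_2^{-1}\sinh2\alpha_2-\cosh2\alpha_2.$$
The right side decreases from $1$, and reaches $-1$ when $\alpha_2\tanh\alpha_2=1$, at $\alpha_2\approx1.2$. So there is an arc leaving $0$ in the direction $e^{i\pi/3}$ and ending on the line $\alpha_1=\pi/2$. It lies in $\Theta$ if $c_0$ is small. The derivative $-\tan^2\alpha$ has modulus $\asymp|\alpha|^2$ along it, and $\alpha-\tan\alpha$ runs from $0$ to $\pi/2$.

In Case I the left side of \eqref{eq:curve} is $\alpha-\tan\alpha+O(\epsilon|\alpha|^3)$ near this arc. Rouch\'e's theorem gives a locally unique simple solution, with relative displacement $O(\epsilon)$ from that for the disc. The second symmetry continues it to $\pi/2\le\tau<\pi$.

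Differentiating $B=(\alpha-\tau)B'$ gives $d\log L/d\tau=1/(\alpha-\tau)=2L/B$. Hence $d\theta/d\tau=4|L|^2|B|^{-2}\Im\alpha$, and \eqref{eq:dtheta} follows.
\end{proof}

The next identity simplifies the constant in Theorem \ref{thm:main}.

\begin{lemma}\label{l:area}
In Case I, $\int_0^\pi\varrho(\theta)\cos2\theta\,d\theta=-|\mco|/(2\pi)$.
\end{lemma}

\begin{proof}
The holomorphic form $\Omega=DD_{12}\,ds\wedge ds'$ is closed. By the classical formula for the mean chord length, its integral over the real cylinder
$$(y,\tau)\mapsto(\ell(y),\ell(y+2\tau)),\qquad y\in\Real/2\pi\Integers,\quad0<\tau<\pi,$$
is $2\pi|\mco|$. The cylinder $(y,\tau)\mapsto(Z(y),Z(y+2\alpha(\tau)))$ has the same boundary and is linearly homotopic to the first. So it gives the same integral.

On the second cylinder $\Omega=D\,dp\wedge ds$. Write $dp\wedge ds=g(y,\alpha)\,d\alpha\wedge dy$. Since $dD=p(s')\,ds'-p(s)\,ds$, this form is invariant under $y\mapsto y+2\alpha$. Thus $g$ has periods $2\pi$ and $2\alpha$ in $y$, and is independent of $y$. By \eqref{eq:ident}, $g=L'(\alpha)$. Therefore, by \eqref{eq:dtheta},
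$$2\pi|\mco|=-2\pi\int B\,dL=-4\pi\int_0^\pi L^2\,d\tau=-4\pi^2\int_0^\pi e^{-2i\theta}\varrho\,d\theta.\qedhere$$
\end{proof}

\section{Bounds on the imaginary parts of some phases}\label{s:phases}

Let $0<\theta\le\pi/2$ in Case I, and $0<\theta\le\theta_0$ in Case II. Let $\alpha$ be the corresponding point of the curve in Lemma \ref{l:curve}, and set $\omega=e^{i\theta}$. Then $\omega L>0$ and $\omega A\in\Real$. \emph{The constants in this section do not depend on $\theta$.} This is what allows a single $\epsilon$ to serve for a whole sheet.

Put $\phi=P/L$, choosing $P$ so that the periodic function $\phi(s)-s$ has mean zero. Let $\gamma$ be the curve on which $\phi$ is real. By Lemmas \ref{l:kam} and \ref{l:curve}, in a strip,
\begin{equation}\label{eq:p}
|1-p|\asymp\Im(1-p)\asymp|\alpha|^2\asymp\theta.
\end{equation}
Moreover $p-L$ and $\phi-s$ are $O(\epsilon\theta)$ in Case I and $O(\theta)$ in Case II. For $t\ge0$ the principal root $q_t=(1-t^2p^2)^{1/2}$ is therefore holomorphic and nonzero.

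Let $t_0=0$ in Case I, and let $t_0<1$ be close to $1$ in Case II. For $t_0\le t\le1$ put
$$\eta_t(s)=\arccos(tp(s)),\quad\eta^0=\arccos(tL),\quad h=(\theta+1-t)^{1/2},\quad b=\theta/h.$$
Note that $c\theta\le b\le h$. Our small parameter is $\sigma=\epsilon$ in Case I and $\sigma=h$ in Case II. Thus $p-L$ and $\phi-s$ are $O(\sigma b)$.

By \eqref{eq:p}, $1-tp$ has modulus $\asymp h^2$ and argument in $[0,\pi-c]$. It follows that $|\eta_t|$, $|q_t|$ and $\sin\Re\eta_t$ are all $\asymp h$. Since $\sin\Re\eta_t\,\sinh\Im\eta_t=-t\Im p$,
\begin{equation}\label{eq:eta}
\Im\eta_t\asymp tb,\qquad\Im\eta^0\asymp tb,\qquad\eta_t-\eta^0=O(|p-L|/h).
\end{equation}

Let $s_+(s,\eta)$ be the next point of the billiard trajectory leaving $s$ at angle $\eta$, so that $-D_1(s,s_+)=\cos\eta$. This is a real holomorphic function. In Case I it equals $s+2\eta+O(\epsilon\eta)$ for $|\eta|<3$. In Case II it equals $s+2\eta/\kappa(s)+O(\eta^2)$ for small $\eta$. Set $T_ts=s_+(s,\eta_t(s))$; then $T_1=T$.

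By \eqref{eq:eta}, $T_t$ differs by $O(b)$ in a strip from the real map $s_+(\cdot,\Re\eta^0)$. The same holds for the inverses. Also, if $\Im s=O(b)$,
\begin{equation}\label{eq:imT}
\Im T_ts=\Im s+\frac{2\Im\eta_t(s)}{\kappa(\Re s)}+O(\sigma b).
\end{equation}
Define $\Psi_t$ by $\Psi_t(T_ts)=tP(s)+D(s,T_ts)$. Then $\Psi_t(s+2\pi)=\Psi_t(s)+2\pi tL$, and
\begin{equation}\label{eq:Psi}
\Psi_t'(T_ts)=D_2(s,T_ts),\qquad(\partial_t\Psi_t)(T_ts)=P(s),\qquad\Psi_1=P+A.
\end{equation}

\begin{lemma}\label{l:phase}
Suppose $\epsilon$ is small in Case I, and $1-t_0$ and $\theta_0$ are small in Case II. Then for $s\in\gamma$ and $t_0\le t\le1$ the following hold.
\begin{enumerate}
\item[(a)] On the line $s'=T_ts+x$, $-\pi\le x\le\pi$,
$$|\Im(\omega D(s,s'))|-\Im(\omega\Psi_t(s'))\le-c\theta x^2.$$
At $x=0$ we have $\Im(\omega D)\ge c\theta$. If $t=1$, then $\Im\phi\ge c\theta$ on this line.
\item[(b)] $\Im(\omega\Psi_t(s))\ge c\theta(1-t)$.
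\item[(c)] There is a smooth $\chi\ge0$ on $[0,2\pi]$, vanishing near the endpoints, such that on the path $\phi(s')=\phi(s)+x+i\chi(x)$
$$\Im\big(\omega(D(s,s')+\Psi(s'))\big)\ge\min_\gamma\Im(\omega\Psi)+c\theta\sin(x/2).$$
Here $\Psi$ may be $\Psi_t$, or $t'P$ with any $t'\ge t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $F(x)=\Im(\omega(D(s,s')-\Psi_t(s')))$ has period $4\pi$, and $F(0)=F'(0)=0$. Replacing $x$ by $x+2\pi$ changes the sign of $D$ and leaves $\Im(\omega\Psi_t)$ unchanged. So the first two claims follow once we show
\begin{equation}\label{eq:F}
F(x)\le-cb\operatorname{dist}(x,4\pi\Integers)^2.
\end{equation}

With $s_-=T_t^{-1}s'$ we have $\Psi_t'(s')=tp(s_-)+(D_1+D_2)(s_-,s')$. The first term is $tL+O(\sigma b)$. The function $D_1+D_2$ is real, and it and its gradient are $O(\sigma)$ at the points in question. (In Case II it vanishes to third order on the diagonal.) So in a strip the second term is a real function of size $O(\sigma)$, plus $O(\sigma b)$. On our line $\Im s'=O(b)$, and $\omega=1+O(b)$, while $\omega L$ is real. Hence $\Im(\omega\Psi_t)$ is constant on the line up to an error $O(\sigma b)$ in $C^2$.

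In Case I, $D-2\sin\frac{s'-s}2$ is real and $O(\epsilon)$. The number $T_ts-s-2\eta^0$ is $O(\epsilon)$, with imaginary part $O(\epsilon b)$. As $\omega\cos\eta^0$ is real,
$$\Im\big(2\omega\sin(\eta^0+x/2)\big)=2\beta\cos(x/2),\qquad\beta=\Im(\omega\sin\eta^0).$$
Computing the amplitude of the left side gives $\beta^2=\sin^2\theta+\sinh^2\Im\eta^0\asymp b^2$. By continuity from $t=0$, $\beta>0$. Thus
$$F=2\beta\cos(x/2)+\text{const}+O(\epsilon b)\quad\text{in }C^2.$$

In Case II, $v=\Im s'\asymp b$ by \eqref{eq:imT}, while $\Im s$, $\omega-1$ and $v^2$ are $O(\sigma b)$. Taylor's formula gives
$$F=v\,D_2(\Re s,\Re s')+\text{const}+O(\sigma b)\quad\text{in }C^2.$$
For real arguments $D_2\le1$, with equality only if $s'-s\in4\pi\Integers$, and $D_{222}(s,s)=-\kappa^2/4$. At $x=0$ we have $s'-s=O(\sigma)$.

In both cases $F/b$ is $C^2$-close to a function with a unique, nondegenerate, global maximum near $x=0$. Since $F(0)=F'(0)=0$, \eqref{eq:F} follows. The last claim of (a) follows from \eqref{eq:eta} and \eqref{eq:imT}.

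(b) By \eqref{eq:Psi}, $\omega\Psi_1$ is real on $\gamma$, and
$$\Im(\omega\Psi_t(s))=-|L|\int_t^1\Im\phi(T_{t'}^{-1}s)\,dt'.$$
By \eqref{eq:eta} and \eqref{eq:imT}, $-\Im\phi(T_{t'}^{-1}s)\ge(ct'-C\sigma)b$, with $b$ and $\sigma$ evaluated at $t'$. This is at least $c't'\theta$, except in Case I on an interval $t'\le C'\epsilon$. On that interval it is at least $-C'\epsilon\theta$. Integrating gives (b).

(c) Let $s_0'\in\gamma$ be the point with $\phi(s_0')=\phi(s)+x$. In Case I,
$$\Im(\omega D(s,s_0'))=2\sin(x/2)\,(\sin\theta+O(\epsilon\theta)),$$
and we take $\chi=0$.

In Case II, $\Im(\omega D(s,s'_0))\ge-C\theta$ for all $x$. Also $\omega(s_0'-s)=|L|\int p^{-1}d\phi$ has imaginary part at least $c\theta x$, by \eqref{eq:p}, and $\Im(\omega(D-s_0'+s))=O(\theta x^3)$. The same argument applies near $x=2\pi$. So for some fixed $x_0>0$ we have $\Im(\omega D(s,s_0'))\ge c\theta\sin(x/2)$ when $x$ is within $x_0$ of $0$ or $2\pi$.

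For $x_0/2\le x\le2\pi-x_0/2$ and real arguments, $D_2\ge-1+c$. If $1-t_0$ and $\theta_0$ are small, the derivative of $\omega(D+\Psi)$ with respect to $\phi(s')$ therefore has real part at least $c/2$ near this part of $\gamma$. Take $\chi$ supported in this interval and equal to $M\theta$ on $[x_0,2\pi-x_0]$, with $M$ large and fixed.
\end{proof}

\section{The zeros of $f_m$ in a sector}\label{s:zeros}

For $\Im\lambda>0$ let $\mcv$ and $\mcj$ be the operators on $\Real/2\pi\Integers$ with kernels $H_0^{(1)}(\lambda|z(s)-z(s')|)$ and $J_0(\lambda|z(s)-z(s')|)$. The single layer operator $\mcv:L^2\to H^1$ is invertible. Let $\mathcal E_\pm$ have kernels $(2\pi)^{-1/2}e^{\pm i\lambda z(s)\cdot\xi}$, $\xi\in\mathbb S^1$. Writing scattered waves as single layer potentials gives the standard formula $S-I=-2\mathcal E_+\mcv^{-1}\mathcal E_-$, up to conventions which do not affect $f_m$. Since $\mathcal E_-\mathcal E_+=\mcj$,
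\begin{equation}\label{eq:sym}
f_m(\lambda)=\det(I-2m\mcv^{-1}\mcj),\qquad\overline{f_m(\lambda)}=f_{-m}(-\bar\lambda).
\end{equation}
In particular, $f_m$ depends continuously on the obstacle.

For holomorphic periodic $g$, the formula
$$\mcv g(s)=\int_s^{s+2\pi}H_0^{(1)}(\lambda D(s,s'))g(s')\,ds'$$
extends $\mcv g$ holomorphically, and the path may be deformed within $0<\Re(s'-s)<2\pi$. The integrand of $\mcj g$ is holomorphic and periodic. Put $\mcg=\mcv-2m\mcj$.

\begin{lemma}\label{l:null}
If $f_m(\lambda)=0$, there is a periodic $\psi\not\equiv0$ with $\mcg\psi=0$. It is holomorphic in a strip independent of $\lambda$, which contains $\gamma$, and $\int_\gamma\psi\,\mcg g\,ds=0$ for all periodic $g$ holomorphic in that strip.
\end{lemma}

\begin{proof}
A solution $\psi\in L^2$ exists by \eqref{eq:sym}. The kernel of $\mcg$ is
$$\frac{2i}\pi\log\Big|2\sin\frac{s-s'}2\Big|\Big(1+M_1\sin^2\frac{s-s'}2\Big)+M_2,$$
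where $M_1,M_2$ are periodic and holomorphic wherever $\log Q$ is. Taking Fourier coefficients, we obtain
$$|\hat\psi(n)|\le C_\lambda n^{-2}\sum_ke^{-a|n-k|}|\hat\psi(k)|,\qquad n\ne0,$$
with $a$ independent of $\lambda$. Let $a'<a$. For $|n|$ large, independently of $M$, the quantity $e^{a'\min(|n|,M)}|\hat\psi(n)|$ is then at most half its supremum over $n$. That supremum is thus bounded independently of $M$, so $\psi$ is holomorphic in $|\Im s|<a'$. The last claim follows from the symmetry of the kernel and Cauchy's theorem.
\end{proof}

Fix $m$ and $\theta_1>0$, on which constants may now depend. Let $|\lambda|$ be large and $\theta=\arg\lambda\ge\theta_1$, with $\theta$ as in Section \ref{s:phases}. Set
$$\nu=\lambda L>0,\qquad\varepsilon_n=\nu^{-1/4}(|n|+\nu)^{-3/4}.$$
Thus $\lambda P=\nu\phi$.

\begin{lemma}\label{l:wkb}
Let $a$ be holomorphic and bounded on the part of the strip used below. The following hold uniformly for $s\in\gamma$.
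\begin{enumerate}
\item[(a)] If $a$ is periodic, $n\in\Integers$ and $t=n/\nu\ge(1+t_0)/2$, then
$$\mcv(ae^{in\phi})=\frac{2}{\lambda q_t}e^{in\phi}(a+O(\varepsilon_n)).$$
\item[(b)] If $t_0\le t\le1$ and $ae^{i\lambda\Psi_t}$ is periodic, then $\mcv(ae^{i\lambda\Psi_t})=O(\nu^{-1}e^{-c\nu(1-t)})$ and
$$\mcj(ae^{i\lambda\Psi_t})=\frac i\lambda e^{it\nu\phi}\big(j_t\cdot(a\circ T_t)+O(\nu^{-1})\big).$$
Here $j_t^2=T_t'/(DD_{12})(s,T_ts)$ and $j_t=q_t^{-1}(1+O(\sigma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mcv$ we use the path of Lemma \ref{l:phase}(c) and the bound $|H_0^{(1)}(\zeta)|\le C|\zeta|^{-1/2}e^{-\Im\zeta}$, valid for $|\arg\zeta|\le\pi$. With Lemma \ref{l:phase}(b), this gives the first estimate in (b).

In (a), cut off smoothly near the endpoints of the path. Two integrations by parts show that the rest contributes $O(n^{-2}e^{-c\nu})$. By periodicity the two ends combine into an integral over a neighborhood of $x=0$, where $\phi(s')=\phi(s)+x$. There the argument of the Hankel function is $\zeta|x|(1+O(x))$, with $\zeta=\nu/p(s)$ and $\Im\zeta\ge c\nu$. Freezing the coefficients at $x=0$ gives the main term, since $ds'/dx=\zeta/\lambda$ at $x=0$ and
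$$\int_\Real H_0^{(1)}(\zeta|x|)e^{inx}\,dx=\frac2{\zeta q_t}.$$
The error is the Fourier transform at $n$ of a function whose $k$th derivative, for $k\le2$, is $O(|x|^{1-k}|\nu x|^{-1/4}e^{-c\nu|x|})$. Splitting at $|x|=1/n$ and integrating by parts twice bounds it by $C\nu^{-1/4}n^{-7/4}$. As $|\lambda q_t|\asymp n$, this proves (a).

For $\mcj$ we integrate over the line of Lemma \ref{l:phase}(a). Since $|J_0(\zeta)|\le e^{|\Im\zeta|}$, only a neighborhood of $x=0$ matters. There $\Im(\lambda D)\ge c\nu$, so
$$J_0(\lambda D)=(2\pi\lambda D)^{-1/2}e^{-i\lambda D+i\pi/4}(1+O(\nu^{-1})).$$
The phase $\Phi=\Psi_t-D$ has a critical point at $x=0$, with value $tP(s)$ and $\Im(\omega\Phi'')\ge c$. Differentiating the first identity in \eqref{eq:Psi} gives $\Phi''=D_{12}/T_t'$ at that point. Laplace's method yields the coefficient $i(\lambda D)^{-1/2}(\lambda\Phi'')^{-1/2}$, with principal roots. Up to factors $1+O(\sigma)$ we have $D=2q_t/\kappa$ and $\Phi''=\kappa q_t/2$, which identifies the branch of $j_t$.
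\end{proof}

\begin{lemma}\label{l:approx}
Let $\psi$ be as in Lemma \ref{l:null}, and in Case II let $\theta_0$ be small enough. For each $n\in\Integers$ there is a function $w_n$ on $\gamma$ with
$$\int_\gamma\psi w_n\,ds=0,\qquad\sup_\gamma|w_n-e^{in\phi}|\le C\big(\varepsilon_n+e^{-c||n|-\nu|}\big).$$
\end{lemma}

\begin{proof}
By the reflection symmetry we may assume $n\ge0$. Put $t=n/\nu$.

\emph{Suppose $t\ge1$.} Take $w_n=\mcg g$ with $g=\frac12\lambda q_te^{in\phi}$. By Lemma \ref{l:wkb}(a), $\mcv g=e^{in\phi}+O(\varepsilon_n)$. To bound $\mcj g$, write $|e^{in\phi}|=|e^{i\lambda\Psi_1}|e^{-(n-\nu)\Im\phi}$ and integrate over the line of Lemma \ref{l:phase}(a) for $t=1$. This gives
$$|\mcj g|\le C\nu t\,e^{-c(n-\nu)}\int_{-\pi}^{\pi}\nu^{-1/2}e^{-c\nu x^2}dx\le C'e^{-c'(n-\nu)}.$$

\emph{Suppose $t_0\le t<1$.} Take $w_n=\mcg(\lambda ae^{i\lambda\Psi_t})$, where $a\circ T_t=i/(2mj_t)$, and apply Lemma \ref{l:wkb}(b).

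\emph{Suppose $0\le t<t_0$.} This occurs only in Case II, where $m=1$ and the kernel of $\mcg$ is $-H_0^{(2)}(\lambda|z(s)-z(s')|)$. The function
$$U(Y)=\int_0^{2\pi}\psi(s)H_0^{(2)}(\lambda|z(s)-Y|)\,ds$$
solves $(\Delta+\lambda^2)U=0$ in $\mco$ and vanishes on $\partial\mco$. As $\lambda^2\notin\Real$, it vanishes in $\mco$. Interpret $|z-Y|$ as the principal root of $(z-Y)\cdot(z-Y)$. By analytic continuation, $U(Y)=0$ for complex $Y$ with $\Re Y\in\mco$ and $|\Im Y|<\operatorname{dist}(\Re Y,\partial\mco)$.

We superpose these complex point sources, which are Gaussian beams \cite{De}. With $\mathbf n$ the outward normal of $\mco$, put
$$\mathbf e=-tp\,z'+q_t\mathbf n,\qquad Y=z-d\,\mathbf e,\qquad r(s,s')=|z(s)-Y(s')|,$$
where $d=d_1+id_2$ is a constant. Then $\mathbf e\cdot\mathbf e=1$ and $r(s,s)=d$. The phase
$$\Phi(s,s')=tP(s')-tP(s)+d-r(s,s')$$
satisfies $\Phi=\partial_{s'}\Phi=0$ on the diagonal.

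Consider first the limit $\theta=0$, in which $p=1$, $\gamma=\Real$ and $\mathbf e$ is real. Choose $d_1>0$ so that $z-d_1\mathbf e\in\mco$ for all $s$ and all $t\le t_0$. Then choose $d_2>0$ less than half the least distance from these points to $\partial\mco$. Let $X_1$ and $X_2$ be the components of $z(s)-z(s')+d_1\mathbf e(s')$ along and across $\mathbf e(s')$. Then
$$r^2=(X_1+id_2)^2+X_2^2.$$
Comparing real and imaginary parts shows that $\Im r\le d_2$, with equality only if $X_2=0$ and $X_1>0$. By convexity this means $s=s'$ modulo $2\pi$. Near the diagonal $d_2-\Im r\asymp X_2^2\asymp(s-s')^2$. Hence
$$\Im(\omega\Phi(s,s'))\ge c\sin^2\Big(\frac{\phi(s)-\phi(s')}2\Big),\qquad s,s'\in\gamma.$$
This persists for $\theta\le\theta_0$, if $\theta_0$ is small, because the left side changes little in $C^2$ and still vanishes to second order on the diagonal. For such $\theta$ we also have $U(Y(s'))=0$ for $s'\in\gamma$, and the contour defining $U$ may be moved to $\gamma$.

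Thus, for any smooth periodic $a$,
$$w_n(s)=\lambda\int_\gamma H_0^{(2)}(\lambda r(s,s'))e^{in\phi(s')+i\lambda d}a(s')\,ds'$$
satisfies $\int_\gamma\psi w_n\,ds=0$. By the asymptotics of $H_0^{(2)}$ and Laplace's method, $w_n=e^{in\phi}(a_1a+O(\nu^{-1}))$, with $a_1$ smooth, periodic and bounded away from zero. Take $a=1/a_1$.
\end{proof}

\begin{prop}\label{p:excl}
If $f_m(\lambda)=0$, with $\lambda$ as above, then $\lambda=\lambda_{k,j}+O(1/\nu)$ for some integers $k,j$ with $k=\nu+O(1)$ and $\pi j/k=\tau+O(1/\nu)$. Here $\tau$ corresponds to $\theta=\arg\lambda$.
\end{prop}

\begin{proof}
Put $c_n=\int_\gamma\psi e^{in\phi}ds$, and normalize $\psi$ so that $\sum|c_n|^2=1$. Since $\phi$ is a real coordinate on $\gamma$, Parseval's identity gives $\int_\gamma|\psi||ds|\le C$. By Lemma \ref{l:approx},
$$\sum_{||n|-\nu|>M}|c_n|^2\le C(\nu^{-1}+e^{-cM}).$$
So there is an $n$ with $||n|-\nu|\le C$ and $|c_n|\ge c$. Reflecting if necessary, we may assume $n>0$.

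Let $y(s)$ be the inverse of $Z$, let $q=q_1$, and define the periodic functions
$$E_k=q^{-1/2}(y')^{1/2}e^{i\nu\phi+i(k-\nu)y},\qquad k\in\Integers.$$
The quotient $e^{in\phi}/E_n$ is periodic, holomorphic and bounded in a strip in $y$ which contains $y(\gamma)$ well in its interior. Expanding it in powers of $e^{iy}$ gives $e^{in\phi}=\sum\beta_kE_k$, with $|\beta_k|\le C$ and $\sup_\gamma|\beta_kE_k|\le Ce^{-c|k-n|}$. Hence there is a $k=\nu+O(1)$ with
\begin{equation}\label{eq:pair}
\Big|\int_\gamma\psi E_k\,ds\Big|\ge c.
\end{equation}

The product $DD_{12}$ equals the product of the sines of the angles which the chord makes with $\partial\mco$. So $j_1=(T')^{1/2}q^{-1/2}(q\circ T)^{-1/2}$. We also have $y\circ T=y+2\alpha$, $\Psi_1=P+A$ and $\lambda A+2\nu\alpha=\lambda B$. Lemma \ref{l:wkb} now gives, on $\gamma$,
\begin{equation}\label{eq:model}
\mcg\big(\tfrac12\lambda qE_k\big)=\big(1-im\,e^{-i\lambda B(\alpha)+2ik\alpha}\big)E_k+O(\nu^{-1}).
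\end{equation}
By Lemma \ref{l:null} and \eqref{eq:pair}, the factor in parentheses is $O(\nu^{-1})$. Therefore, for some $j\in\Integers$,
\begin{equation}\label{eq:quant}
\lambda B(\alpha)=2k(\alpha-\tau_{k,j})+O(\nu^{-1}).
\end{equation}
Since $\lambda B(\alpha)=2\nu(\alpha-\tau)$, we get $\tau_{k,j}=\tau+O(\nu^{-1})$, and so $\alpha=\alpha(\tau_{k,j})+O(\nu^{-1})$. By \eqref{eq:curve}, the function $\alpha\mapsto2k(\alpha-\tau_{k,j})/B(\alpha)$ is stationary at $\alpha(\tau_{k,j})$, with value $\lambda_{k,j}$. Thus \eqref{eq:quant} gives $\lambda=\lambda_{k,j}+O(\nu^{-1})$.
\end{proof}

In Case I, \eqref{eq:sym} and Lemma \ref{l:curve} extend this proposition to $\theta_1\le\theta\le\pi-\theta_1$. Indeed, $\lambda\mapsto-\bar\lambda$ takes the point $\lambda_{N,j}$ for $m$ to the point $\lambda_{N,N-j}$ for $-m$.

\section{A complex-analytic result}\label{s:ca}

Proposition \ref{p:excl} says nothing about zeros whose arguments tend to $0$ or $\pi$. The following result shows that their number is determined by the other zeros and the boundary values.

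\begin{prop}\label{p:ca}
Let $f$ be holomorphic near $\{\Im\lambda\ge0,\ |\lambda|\ge r_0\}$, with no zeros on the boundary of this set, and with $\log|f|\le C|\lambda|^2$. Suppose that, as $r\to\infty$,
$$\log|f(\pm r)|=O(r),\qquad\arg f(r)-\arg f(-r)=-2\pi\beta r^2+O(r),$$
where the arguments are continuous in $r$. Suppose also that, whenever $0<\theta_1<\theta_2<\pi$, the number of zeros with $|\lambda|\le r$ and $\theta_1\le\arg\lambda\le\theta_2$ is $r^2\int_{\theta_1}^{\theta_2}\varrho+o(r^2)$, with $\varrho$ bounded and continuous. Then the number of all zeros with $|\lambda|\le r$ is
$$n(r)=\Big(2\int_0^\pi\varrho(\theta)\sin^2\theta\,d\theta-\beta\Big)r^2+o(r^2).$$
\end{prop}

\begin{proof}
Put $v(t,\theta)=\log|f(e^{t+i\theta})|$ and $F(t)=\int_0^\pi v\,d\theta$. The argument principle on a half annulus gives, for almost every $t$,
\begin{equation}\label{eq:jensen}
n(e^t)=\frac1{2\pi}F'(t)-\beta e^{2t}+O(e^t).
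\end{equation}
Integrating, and using the upper bound on $f$, we find that $n(e^t)$ and $\int_0^\pi|v|\,d\theta$ are $O(e^{2t})$.

Let $\chi\in C_c^\infty(\Real)$ and $\tilde\chi=\int e^{2t}\chi\,dt$. We solve $\Delta\Phi=\chi(t)$ on $\Real\times[0,\pi]$, with $\Phi=0$ on the boundary, by expanding in the functions $\sin k\theta$. Only odd $k$ occur. For $k\ge3$ take the decaying solution, and for $k=1$ the solution which vanishes for large positive $t$. Then $\Phi$ and its derivatives are $O(e^{-3t})$ as $t\to\infty$ and $O(e^{-t})$ as $t\to-\infty$.

The function $\varphi(\theta)=\int e^{2t}\Phi\,dt$ solves $\varphi''+4\varphi=\tilde\chi$, vanishes at $0$ and $\pi$, and is symmetric about $\pi/2$. Hence $\varphi=\frac12\tilde\chi\sin^2\theta$.

Write the zeros as $e^{t_j+i\theta_j}$. Green's formula on $t\ge\log r_0$ gives, as $T\to\infty$,
$$\int\chi(t-T)F(t)\,dt=2\pi\sum_j\Phi(t_j-T,\theta_j)+O(Te^T).$$
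We have $n(r)=O(r^2)$, and $\Phi$ vanishes on the boundary. So the zeros with $|t_j-T|$ large, or with $\theta_j$ near $0$ or $\pi$, contribute an arbitrarily small multiple of $e^{2T}$. The others have asymptotic density $2e^{2t}\varrho(\theta)\,dt\,d\theta$. The right side is therefore
$$2\pi e^{2T}\Big(\tilde\chi\int_0^\pi\varrho\sin^2\theta\,d\theta+o(1)\Big).$$
Apply this with $-\chi'$ in place of $\chi$, and use \eqref{eq:jensen}. We obtain
$$e^{-2T}\int\chi(t-T)n(e^t)\,dt\longrightarrow\tilde\chi\Big(2\int_0^\pi\varrho\sin^2\theta\,d\theta-\beta\Big).$$
Since $\chi$ is arbitrary and $n$ is monotone, the proposition follows.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:bs}]
Part (1) follows from Propositions \ref{p:ch} and \ref{p:excl}.

For part (2), let $\pi j/N$ range over a compact subset of $(0,\tau_0)$. In Case II we decrease $\tau_0$, and then the $\theta_0$ of the theorem, so that the corresponding angles lie in the range of Proposition \ref{p:excl} for all obstacles on our path. With $W(\tau)=1/L(\alpha(\tau))$,
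\begin{equation}\label{eq:lattice}
\lambda_{N,j}=NW(\pi j/N)+\tfrac i2\log(im)\,W'(\pi j/N)+O(1/N).
\end{equation}
Since $\arg W=\theta$ has positive derivative, the homogeneous map $(N,\xi)\mapsto NW(\xi/N)$ is a diffeomorphism between sectors. The second term in \eqref{eq:lattice} is homogeneous of degree zero. So for large $N$ distinct points $\lambda_{N,j}$ are separated by a fixed distance, uniformly along the path.

By Proposition \ref{p:excl}, a circle of small fixed radius about $\lambda_{N,j}$ then contains no zero of $f_m$, for any obstacle on the path. The center and $f_m$ vary continuously, so the number of zeros inside the circle is the same as for the disc. All of them lie within $C/N$ of the center.

For the disc,
$$f_m=\prod_{n\in\Integers}\big(1-2mJ_n(\lambda)/H_n^{(1)}(\lambda)\big),$$
and $E_k$ is a multiple of $e^{iks}$. At a zero of the $n$th factor we may take $\psi=e^{-i|n|s}$, and then \eqref{eq:pair} forces $k=|n|$. So only the two equal factors with $n=\pm N$ can vanish inside our circle. By Lemma \ref{l:wkb}(a) and \eqref{eq:model}, together with the symmetry \eqref{eq:sym}, each of them equals
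$$1-im\,e^{-i\lambda B(\alpha)+2iN\alpha}+O(1/N)=1-e^{-iB(\alpha(\tau_{N,j}))(\lambda-\lambda_{N,j})}+O(1/N)$$
there. We used that $\alpha=\alpha(\tau_{N,j})+O(1/N)$ and $\lambda B'(\alpha)-2N=O(1)$. By Rouch\'e's theorem each factor has exactly one zero inside the circle.
\end{proof}

Theorem \ref{thm:bs} and \eqref{eq:lattice} reduce counting in a closed sector to counting lattice points. Let $[\theta_1,\theta_2]$ correspond to $[\tau_1,\tau_2]$. The number of pairs $(N,j)$ with $\tau_1\le\pi j/N\le\tau_2$ and $N|W(\pi j/N)|\le r$ is $\frac{r^2}{2\pi}\int_{\tau_1}^{\tau_2}|L|^2d\tau+O(r)$. Each pair gives two zeros, so by \eqref{eq:dtheta}
\begin{equation}\label{eq:sector}
\#\{\lambda:f_m(\lambda)=0,\ |\lambda|\le r,\ \theta_1\le\arg\lambda\le\theta_2\}=r^2\int_{\theta_1}^{\theta_2}\varrho+O(r).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By symmetry, \eqref{eq:sector} with $m=1$ counts the resonances with $-\theta_2\le\arg\lambda\le-\theta_1$. By \cite{SZ1}, for a smooth strictly convex obstacle the number with $|\lambda|\le r$ and $-\theta_1<\arg\lambda<0$ is at most $C\theta_1^{3/2}r^2$ once $r\ge r(\theta_1)$. Letting $\theta_1\to0$ gives the first claim.

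For the second, Lemmas \ref{l:kam} and \ref{l:curve} give $\theta=\frac{\sqrt3}4K^3|\alpha|^2$ and $\varrho=2|\alpha|/(\sqrt3\pi)$, each up to a factor $1+O(|\alpha|)$. It remains to integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The count in sectors is \eqref{eq:sector}. For the total count we may assume $m>0$, since $n_{-m}=n_m$. We check that $f_m$ satisfies the remaining hypotheses of Proposition \ref{p:ca}, using three known facts.
\begin{itemize}
\item For $\Im\lambda\ge0$ and $|\lambda|\ge1$, the singular values of $S(\lambda)-I$ satisfy $s_j\le Ce^{C|\lambda|-j/C}$. This follows as in \cite[Section 2]{C2}, the cut-off resolvent of a convex obstacle being polynomially bounded there.
\item For $r\to\infty$, $\|S(r)-I\|_{\rm tr}=O(r)$; see \cite[Proposition 2.3]{C1} or \cite[Lemma 2.2]{C2}.
\item The scattering phase satisfies $\arg\det S(r)=-\frac12|\mco|r^2+O(r)$; see \cite[(2.3)]{C1} and the references there.
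\end{itemize}
The first gives $\log|f_m|\le C|\lambda|^2$ for $|\lambda|\ge1$. For $r>0$, unitarity and the computation in \cite[proof of Proposition 2.4]{C1} give
\begin{align*}
f_m(r)&=\det S(r)\,\det\big(I+(m-1)(I-S(r)^*)\big),\\
f_m(-r)&=\det\big(I+m(I-S(r)^*)\big).
\end{align*}
For $c\ge0$ the normal operator $I+c(I-S^*)$ has spectrum in $\Re\zeta\ge1$. The trace of its principal logarithm is thus continuous in $r$, and is $O(r)$ by the second fact. Hence $f_m$ has no real zeros, and the hypotheses hold with $\beta=|\mco|/(4\pi)$.

Only finitely many resonances on $\Lambda_m$ have modulus less than $r_0$ \cite{V}. By Propositions \ref{p:ch} and \ref{p:ca} and Lemma \ref{l:area},
$$\lim_{r\to\infty}\frac{n_m(r)}{r^2}=\int_0^\pi(1-\cos2\theta)\varrho\,d\theta-\frac{|\mco|}{4\pi}=\int_0^\pi\varrho\,d\theta+\frac{|\mco|}{4\pi}.\qedhere$$
\end{proof}

\end{document}
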